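\documentclass[a4paper,11pt]{article}
\usepackage{latexsym,amsfonts,amsmath,amssymb}

\def\RR{\mathbb{R}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\JJ{\mathbf{J}}
\def\cV{\mathcal{V}}
\def\cU{\mathcal{U}}
\def\Sel{\mathrm{Sel}}
\newcommand{\wb}[1]{\overline{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{A logarithmic approximation for stochastic scheduling on identical machines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This work deals with the non-preemptive scheduling of $n$ independent stochastic jobs on $m$ identical machines, the criterion being the expected total weighted completion time. No restriction is placed on the weights or on the distributions. A list of the jobs is constructed in polynomial time, and the associated strategy is shown to be optimal, among all adaptive strategies, up to a factor $O(\log(2+\min\{n/m,\Delta\}))$, where $\Delta$ is the largest squared coefficient of variation. For general distributions, the earlier guarantees were polynomial in $\Delta$ or at least linear in $m$, even with unit weights. The lower bounds on the optimal cost are obtained by reading all the starts made before a given time as a single series of instantaneous impulses, to which Bellman inequalities are applied. An example with two machines and unit weights shows that no fixed order of the jobs can do better. As a consequence, the adaptivity gap of list strategies is $\Theta(\log n)$ in terms of $n$ and $\Theta(\log\Delta)$ in terms of $\Delta$.
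\end{abstract}

{\small
\noindent{\bf Keywords:} Stochastic scheduling, impulsive control, Markov decision process, list strategy, approximation algorithm, adaptivity gap.

\noindent{\bf AMS subject classification:} Primary 90B36; Secondary 90C40, 68W25.}

\section{Introduction}
Scheduling jobs of random size on parallel machines is one of the basic models of stochastic control in operations research. There are $n$ independent jobs with known distributions and $m$ identical machines. A job cannot be interrupted once started, and the controller wishes to minimize the expected weighted sum of the completion times. On one machine, it is optimal to order the jobs by decreasing ratio of weight to mean \cite{rothkopf66}; this rule is known as WSEPT. It remains optimal on several machines for unit weights and exponential or stochastically ordered sizes \cite{bruno81,weber86,weiss80}. In general, an optimal strategy has to react to the observed sizes and may have to leave machines idle \cite{uetz03}, and computing the optimal cost is \#P-hard \cite{moseley26}.

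The study of approximately optimal strategies began with M\"ohring, Schulz and Uetz \cite{mohring99}. They proved that WSEPT is optimal up to a factor $O(1+\Delta)$, where $\Delta$ is the largest squared coefficient of variation of the sizes; see \cite{jager18,aspern26} for sharper bounds. A polynomial dependence on $\Delta$ is unavoidable for every index rule \cite{eberle19} and for every fixed assignment of jobs to machines \cite{skutella16}.

Guarantees that do not depend on the distributions have proved much harder to obtain. For unit weights, Im, Moseley and Pruhs \cite{im15} achieved the factor $O(\log^2n+m\log n)$. Gupta, Moseley and Zhou \cite{gupta23} asked whether the barriers in $\Delta$ and in $m$ can both be broken. They obtained the factor $\sqrt m\,(\log n)^{O(1)}$ for unit weights and Bernoulli jobs, that is, jobs whose size is either zero or a known value, and they left general distributions open. For Bernoulli jobs, Antoniadis, Hoeksma, Schewior and Uetz \cite{antoniadis25} then gave an approximation scheme for a bounded number of sizes, and the factor $O(\log n)$ in quasi-polynomial time. Hwang \cite{hwang26} has recently given a quasi-polynomial approximation scheme for such jobs, together with a polynomial-time $m$-approximation. To our knowledge, no distribution-free factor sublinear in $m$ was available for general distributions. With weights, no distribution-free guarantee at all is recorded in the recent account \cite{aspern26}.

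The main obstacle is the sensitivity of the cost to the number of machines. A few very long jobs may block all the machines but one, or all of them, and events of very small probability may dominate the criterion. The usual linear relaxations do not detect these events, and an analysis which gives up even one machine may lose an unbounded factor.

\bigskip

Our lower bounds have an analogue in the theory of impulsive control. Dufour and Piunovskiy \cite{dufour15} describe an intervention as a finite series of impulses applied at one time moment. This series is a trajectory of an auxiliary discrete-time Markov Decision Process (MDP) with a total cost, and a Bellman inequality for that MDP bounds the effect of every intervention, however adaptive. They deduce that, in their Markov model, it suffices to intervene at time $0$ and immediately after the natural jumps.

In a schedule, the start of a job is an impulse and a completion is a natural jump. The model is not of the type studied in \cite{dufour15}, and the exact sufficiency result fails \cite{uetz03}. A similar auxiliary MDP is nevertheless available at each time scale. Fix $\theta>0$ and call a job long if its size exceeds $\theta$. A long job started before $\theta$ never releases its machine before $\theta$. As far as blocking is concerned, the clock can thus be stopped, and all the starts made in $[0,\theta]$ form a single intervention. Two Bellman inequalities for this intervention give two lower bounds on the cost of an arbitrary strategy. The first one accounts for rare blocking events, and the second one for the capacity left by the long jobs.

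Let us describe informally the strategy which matches these bounds. It follows a list which is built from its end, in stages. A budget of weight $\omega$ is attached to each stage and doubles from one stage to the next. At each stage,
\begin{itemize}
\item a logarithmic number of time scales $\theta$ is determined from the mean sizes of the jobs not yet placed;
\item for each $\theta$, the jobs which are most likely to be long, per unit of weight, are postponed up to the budget;
\item for each $\theta$, the same is done with the jobs which carry the largest volume of short work, per unit of weight.
\end{itemize}
The postponed jobs form one block of the list, and the order inside a block is arbitrary.

\bigskip

The closest reference to this work is \cite{gupta23}, and several ideas are borrowed from it and from \cite{im15}. Both papers split the list into geometrically decreasing batches. In \cite{gupta23}, the riskiest Bernoulli jobs of each of $O(\log n)$ sizes are postponed, and the short work is averaged over the machines that are not blocked. The analysis there rests on an exchange property of optimal strategies and on an order inside the batches, both specific to Bernoulli jobs. We replace them by the Bellman inequalities and by a concavity argument. Lemma \ref{lem-single} below is essentially taken from \cite{mohring99}, and Lemma \ref{lem-bell}(b) is a form of the capacity constraint of the time-indexed relaxation in \cite{skutella16}. The representation of rare events by Poisson variables is classical.

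Our contributions are the following. For arbitrary weights and distributions, and without additional machines, the list described above is optimal up to a factor
$$O\big(\log(2+\min\{n/m,\Delta\})\big).$$
This answers the question of \cite{gupta23} for general distributions: the dependence on $m$ disappears, and the dependence on $\Delta$ becomes logarithmic. The bound even holds against a controller who learns the size of each job when starting it. In particular, the strategies that intervene only at time $0$ and immediately after the natural jumps are sufficient up to this factor.

We also give an example showing that the logarithm cannot be improved by any strategy which starts the jobs in a fixed order. The adaptivity gap of list strategies is therefore determined up to an absolute constant. Whether an adaptive strategy can achieve a constant factor in polynomial time is not settled here.

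\bigskip

Section \ref{sec-process} presents the controlled process and the auxiliary MDP. The performance criterion is defined in Section \ref{sec-cost}, where the Bellman inequalities and two technical lemmas are proved. The list is constructed and analysed in Section \ref{sec-main}. The example is the subject of Section \ref{sec-example}.

\section{The controlled scheduling process}
\label{sec-process}
In this section we fix the notation and the data of the model. We then define the admissible strategies and explain how a part of a schedule can be read as one intervention.

The indicator of an event $A$ is written $I_A$. We use the convention $0\cdot\infty=0$. The relation $a\lesssim b$ means that $a\le Cb$ for an absolute constant $C$. A Poisson random variable with mean $y$ is denoted by $\Pi_y$.

\subsection{Parameters of the model}
The model is specified by the following data:
\begin{itemize}
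\item the number $m\ge2$ of machines (the case $m=1$ is solved in \cite{rothkopf66});
\item the set of jobs $\JJ=\{1,\ldots,n\}$ and the weights $w_j>0$; we write $w(A)=\sum_{j\in A}w_j$;
\item independent sizes $X_j\ge0$ with means $\mu_j\in\,]0,\infty[$. (Jobs with zero mean can be started first at no cost and are ignored.)
\end{itemize}
We put
$$\Delta=\max_{j\in\JJ}\frac{\mathrm{Var}(X_j)}{\mu_j^2}\in[0,\infty],\qquad \kappa=2+\min\Big\{\frac nm,\Delta\Big\},$$
and $\psi(y)=\PP(\Pi_y\ge m)$ for $y\ge0$, with $\psi(\infty)=1$. For $\theta>0$, job $j$ is called \emph{$\theta$-long} if $X_j>\theta$ and \emph{$\theta$-short} otherwise. Its \emph{hazard} and its \emph{short volume} are
$$h_j(\theta)=-\log\PP(X_j\le\theta)\in[0,\infty],\qquad v_j(\theta)=\EE\big[X_jI_{\{X_j\le\theta\}}\big].$$
Note that $h_j(\theta)\le2\PP(X_j>\theta)$ whenever $\PP(X_j>\theta)\le1/2$.

\subsection{Admissible strategies and construction of the process}
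Let $\xi$ be a random variable independent of the sizes, used for randomization. An admissible strategy selects, for $i=1,\ldots,n$, a job $J_i$ not selected before and a start time $\sigma_i<\infty$. Both are measurable functions of the history
$$H_{i-1}=(\xi,J_1,X_{J_1},\ldots,J_{i-1},X_{J_{i-1}}).$$
It is required that $0\le\sigma_1\le\cdots\le\sigma_n$ and that $\sigma_l+X_{J_l}>\sigma_i$ for at most $m-1$ indices $l<i$. The set of admissible strategies is $\cU$. It contains all the usual non-anticipative strategies, including those with deliberate idleness. It is in fact larger, since the size of a job is disclosed at its start.

The start time of job $j$ is denoted by $S_j$, and its completion time by $C_j=S_j+X_j$. The job is \emph{running} at $t$ if $S_j\le t<C_j$. At most $m$ jobs are running at any time. For any event $A$ defined by $H_{i-1}$, the event $A\cap\{J_i=j\}$ depends only on $\xi$ and on the sizes of the jobs other than $j$. Hence, given $H_{i-1}$, the size $X_{J_i}$ has the original distribution of the selected job, and
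\begin{equation}\label{indep}
S_j\text{ and }X_j\text{ are independent for each }j\in\JJ.
\end{equation}

A \emph{list strategy} uses a deterministic order $J_1,\ldots,J_n$ and takes each $\sigma_i$ as small as possible. It is non-anticipative in the usual sense, and it starts jobs only at time $0$ and at completion times. At any time $t<\sigma_i$, it has $m$ of the jobs $J_1,\ldots,J_{i-1}$ running.

\subsection{The auxiliary model of an intervention}
Fix $\theta>0$. The MDP $\mathcal M_\theta$ has states $(z,f)\in\RR\times\{0,\ldots,m\}$. Here $f$ is the number of machines which are not blocked, and $z$ is an amount of hazard that remains to be cleared. The controller may stop at any step and must stop if $f=0$. Otherwise, an impulse $j\in\JJ$ may be applied. With $h=h_j(\theta)$, it leads
$$\text{to }(z-h,f)\text{ with probability }e^{-h},\qquad\text{to }(z,f-1)\text{ with probability }1-e^{-h}.$$

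Let $u\in\cU$ and $t\le\theta$. The starts with $\sigma_i\le t$ define a policy in $\mathcal M_\theta$: the $i$-th impulse is $J_i$, and the first of the two transitions occurs when this job is $\theta$-short. Indeed, $J_i$ and the event $\{\sigma_i\le t\}$ are determined by $H_{i-1}$, and the outcome has the required conditional law. Moreover $f\ge1$ before each of these impulses, because a $\theta$-long job started in $[0,\theta]$ is still running at $\theta$. From the initial state $(z,m)$, this intervention ends in $(z-Z_\theta(t),f_\theta(t))$, where
$$Z_\theta(t)=\sum_{j\in\JJ}h_j(\theta)I_{\{S_j\le t,\,X_j\le\theta\}},\qquad f_\theta(t)=m-\sum_{j\in\JJ}I_{\{S_j\le t,\,X_j>\theta\}}.$$
The variable $Z_\theta(t)$ is almost surely finite.

Suppose that a real-valued function $G$ satisfies the Bellman inequality
\begin{equation}\label{bell}
G(z,f)\ge e^{-h}G(z-h,f)+(1-e^{-h})G(z,f-1),\qquad z\in\RR,\ f\ge1,\ h\in[0,\infty],
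\end{equation}
the first term on the right being absent when $h=\infty$. Then $G$ is a supermartingale along the series of at most $n$ impulses, and so
\begin{equation}\label{verif}
\EE\,G\big(z-Z_\theta(t),f_\theta(t)\big)\le G(z,m).
\end{equation}

\section{Optimization problem and preliminary results}
\label{sec-cost}
This section defines the criterion and collects three lemmas. The first contains the two consequences of (\ref{verif}) on which the paper rests. The second is a rough lower bound, used only to locate the relevant time scales. The third concerns Poisson tails.

\bigskip

The cost of $u\in\cU$ is $\cV(u)=\EE\sum_jw_jC_j$, and we wish to minimize it. Let
$$U(t)=\sum_{j\in\JJ}w_jI_{\{C_j>t\}},\qquad\wb U(t)=\EE\,U(t).$$
These functions are non-increasing and right-continuous, and
\begin{equation}\label{cost}
\cV(u)=\int_0^\infty\wb U(t)\,dt\ \ge\ \sum_{j\in\JJ}w_j\mu_j.
\end{equation}
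We denote by $\nu_\theta(t)$ the expected number of $\theta$-short jobs running at time $t$.

\begin{lemma}\label{lem-bell}
Let $u\in\cU$ and $\theta>0$. The following assertions hold.
\begin{itemize}
\item[(a)] $\PP(Z_\theta(\theta)<z)\ge\psi(z)$ for all $z\in[0,\infty]$.
\item[(b)] $\displaystyle\nu_\theta(t)\le m-\sum_{j\in\JJ}\PP(C_j\le t)\,h_j(\theta)$ for all $t\in[0,\theta]$.
\end{itemize}
\end{lemma}
\textbf{Proof:}
(a) The cases $z=0$ and $z=\infty$ are clear. Put $G(z,f)=1$ for $z\le0$ and $G(z,f)=\PP(\Pi_z\le f-1)$ for $z>0$. Inequality (\ref{bell}) is obvious for $z\le0$. For $z>0$, $G(z,f)$ is the probability that a unit-rate Poisson process has at most $f-1$ points in $]0,z]$. Condition on its first point. Given that this point exceeds $h$, which has probability $e^{-h}$, the conditional probability is $G(z-h,f)$. Given that it equals $s\le h$, the conditional probability is $\PP(\Pi_{z-s}\le f-2)$ if $s\le z$, and $1$ if $s>z$. In both cases it is at least $G(z,f-1)$. Thus (\ref{bell}) holds, and (\ref{verif}) gives
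$$\PP(Z_\theta(\theta)\ge z)\le G(z,m)=1-\psi(z).$$

(b) The function $G(z,f)=f-z$ satisfies (\ref{bell}), since $he^{-h}\le1-e^{-h}$. Therefore $\EE[f_\theta(t)+Z_\theta(t)]\le m$. All the $\theta$-long jobs started by $t$ are running at $t$, so at most $f_\theta(t)$ running jobs are $\theta$-short. Finally, a job with $C_j\le t$ is $\theta$-short and has been started by $t$, so that $Z_\theta(t)\ge\sum_jh_j(\theta)I_{\{C_j\le t\}}$.
\hfill$\Box$

\bigskip

Number the jobs so that $w_j/\mu_j$ is non-increasing, and let $F=\sum_jw_j\sum_{i\le j}\mu_i$. This is the cost of processing the jobs in this order on one machine when the sizes are equal to the means.

\begin{lemma}\label{lem-single}
For any $u\in\cU$, we have $F\le m\kappa\,\cV(u)$.
\end{lemma}
\textbf{Proof:}
For $i<j$ we have $w_j\mu_i\le w_i\mu_j$, and hence $w_j\mu_i\le\frac12(w_i\mu_i+w_j\mu_j)$. Summing and using (\ref{cost}), we get $F\le n\cV(u)$.

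Assume now that $\Delta<\infty$. The jobs $1,\ldots,l$ are processed at a total rate $r(t)\le m$, so that
$$\sum_{j\le l}\Big(X_jS_j+\frac{X_j^2}2\Big)=\int_0^\infty t\,r(t)\,dt\ge\frac1{2m}\Big(\sum_{j\le l}X_j\Big)^2.$$
Take expectations and use (\ref{indep}), Jensen's inequality and $\EE X_j^2\le(1+\Delta)\mu_j^2$. This yields
$$\sum_{j\le l}\mu_j\Big[\EE C_j+\frac\Delta2\mu_j-\frac1m\sum_{i\le j}\mu_i\Big]\ge0,\qquad l=1,\ldots,n.$$
Since $w_j/\mu_j$ is positive and non-increasing, summation by parts allows us to replace the first factor $\mu_j$ by $w_j$ when $l=n$. Hence $F/m\le(1+\Delta/2)\cV(u)$.
\hfill$\Box$

\bigskip

The next result says that, up to small errors, leaving very few machines free is not more likely than blocking all of them.

\begin{lemma}\label{lem-poisson}
Let $0\le y\le z\le m-\sqrt m$, $d\ge1$ and $x\ge0$. Then
\begin{itemize}
\item[(a)] $\PP(\Pi_y\ge m+x)\le e^{-x(m-y)/m}\,\psi(y)$;
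\item[(b)] $\PP\big(\Pi_y\ge m-\frac{m-z}{16d}\big)\le6\psi(y)+e^{-d}$;
\item[(c)] $\PP\big(\Pi_y\ge m-\frac{m}{16d(m-z)}\big)\le6\psi(y)+6e^{-d}\psi(z)$.
\end{itemize}
\end{lemma}
\textbf{Proof:}
All the left-hand sides vanish if $y=0$, so let $y>0$. Put $\delta=m-y$ and $\delta'=m-z$, so that $\delta\ge\delta'\ge\sqrt m$. Item (a) follows from $\PP(\Pi_y=i+1)\le(y/m)\PP(\Pi_y=i)$ for $i\ge m$, and from $y/m\le e^{-\delta/m}$.

Let us first show that, for an integer $r\ge0$,
\begin{equation}\label{local}
r\delta\le m/2\quad\Longrightarrow\quad\PP(\Pi_y\ge m-r)\le6\psi(y).
\end{equation}
We may take $r\ge1$. Then $r\le\sqrt m/2$ and $y\ge m/2$. For $m\le i<m+r$,
$$\frac{\PP(\Pi_y=i-r)}{\PP(\Pi_y=i)}\le\Big(\frac{m+r}y\Big)^r\le\exp\Big(\frac{r(r+\delta)}y\Big)\le e^{3/2}<5.$$
Summing over these $i$ gives (\ref{local}).

(b) Let $r=\lfloor\delta'/(16d)\rfloor$. By (\ref{local}) we may assume that $r\delta>m/2$, and then $\delta^2>8dm$. The Chernoff bound $\PP(\Pi_y\ge y+s)\le\exp(-s^2/(2(y+s)))$ with $s=\delta-r\ge\delta/2$ gives $\PP(\Pi_y\ge m-r)\le\exp(-\delta^2/(8m))\le e^{-d}$.

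(c) Let $r=\lfloor m/(16d\delta')\rfloor$, and note that $r\le\delta'/16$. Again we may assume that $r\delta>m/2$. Then $\delta>8d\delta'$, so $z-y\ge7d\delta'$. For an integer $i\ge m-r$ we have $i-z\ge\delta'/2$, and
$$\frac{\PP(\Pi_y=i)}{\PP(\Pi_z=i)}=\Big(\frac yz\Big)^ie^{z-y}\le\exp\Big(-\frac{(z-y)(i-z)}z\Big)\le e^{-d}.$$
It remains to sum over $i$ and to apply (\ref{local}) with $z$ in place of $y$, which is allowed since $r\delta'\le m/16$.
\hfill$\Box$

\section{Main results}
\label{sec-main}
We begin with the construction of the list. Two quantities are then attached to each of its blocks: a blocking cost and a critical time scale. Propositions \ref{prop-block} and \ref{prop-scale} show that every admissible strategy pays for both of them, up to a constant factor. Proposition \ref{prop-level} shows that they bound the time spent by the list strategy on the block. Theorem \ref{th-main} and Corollary \ref{cor-main} follow.

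\bigskip

Put $\omega_0=\frac12\min_jw_j$, $\omega_k=2^k\omega_0$ and $L=\lceil\log_2\kappa\rceil+2\ge3$. We will often use the inequality
\begin{equation}\label{geom}
\sum_{k\ge0}\omega_kI_{\{\omega_k<x\}}\le2x,\qquad x\ge0.
\end{equation}
Job $j$ is called \emph{$k$-light} if $w_j\le\omega_k$, and \emph{$k$-heavy} otherwise.

We construct sets $\JJ=P_{-1}\supset P_0\supset P_1\supset\cdots$. Given $P_{k-1}$ and a vector $a\in[0,\infty]^{\JJ}$, the set $\Sel_k(a)$ is obtained as follows. Take the $k$-light jobs of $P_{k-1}$ in non-increasing order of $a_j/w_j$, until their total weight is at least $2\omega_k$ or none is left. In this ordering, $a_j$ may be replaced by any approximation in $[a_j/2,a_j]$. Clearly $w(\Sel_k(a))\le3\omega_k$. Stage $k\ge0$ consists of three steps.
\begin{itemize}
\item Remove $\Sel_k\big((\mu_j)_j\big)$ and $\Sel_k\big((w_j\mu_j)_j\big)$ from $P_{k-1}$, and call the result $P'_k$. If $P'_k=\emptyset$, put $P_k=\emptyset$ and skip the other two steps.
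\item Define
$$\tau_k=\frac1m\sum_{j\in P'_k}\mu_j+\max_{j\in P'_k}\mu_j,\qquad\Theta_k=\{2^i\tau_k:\ i=-L,\ldots,L\}.$$
\item Remove from $P'_k$ the sets $\Sel_k(h(\theta))$ and $\Sel_k(v(\theta))$ for all $\theta\in\Theta_k$, and call the result $P_k$.
\end{itemize}
The construction ends at the first index $K$ with $P_K=\emptyset$, which is reached at the latest when $\omega_k\ge w(\JJ)$. Put $B_k=P_{k-1}\setminus P_k$. No job is $0$-light, so $B_0=\emptyset$ and $P_0=\JJ$. Each stage makes at most $4L+4$ selections, and therefore
\begin{equation}\label{weight}
w(B_k)\le12(L+1)\,\omega_k.
\end{equation}
We denote by $u^*$ the list strategy which takes the blocks in the order $B_K,B_{K-1},\ldots,B_1$, with an arbitrary order inside each block. Thus $P_k$ is an initial segment of the list, and $B_{k+1}$ is its last block.

\bigskip

The first lemma compares a selection with any fractional way of leaving out a weight $\omega_k$.

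\begin{lemma}\label{lem-sel}
Let $Q=\Sel_k(a)$, and let $R\subset P_{k-1}\setminus Q$ consist of $k$-light jobs. If $y\in[0,1]^{\JJ}$ and $\sum_jw_jy_j\le\omega_k$, then
$$\sum_{j\in R}a_j\le\sum_{j\in R\cup Q}(1-y_j)a_j.$$
In particular, for all $P\subset P_{k-1}\setminus Q$ and $A\subset\JJ$,
\begin{equation}\label{integral}
w(A)\le\omega_k\quad\Longrightarrow\quad\sum_{j\in P}a_j\le\sum_{j\notin A}a_j.
\end{equation}
\end{lemma}
\textbf{Proof:}
We may assume that $R\ne\emptyset$, so that $w(Q)\ge2\omega_k$. With $\lambda=\max_{j\in R}a_j/w_j$, we have $a_i\ge\lambda w_i/2$ for all $i\in Q$. If $\lambda=\infty$, the right-hand side is infinite, because $y_i<1$ for some $i\in Q$. Otherwise,
$$\sum_{j\in R}y_ja_j\le\lambda\Big(\omega_k-\sum_{i\in Q}w_iy_i\Big)\le\frac\lambda2\sum_{i\in Q}w_i(1-y_i)\le\sum_{i\in Q}(1-y_i)a_i,$$
which proves the first assertion. For (\ref{integral}), take for $y$ the indicator of $A$ and for $R$ the set of $k$-light jobs of $P$, and note that $A$ contains no $k$-heavy job.
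\hfill$\Box$

\bigskip

From now on, $u\in\cU$ is an arbitrary strategy with finite cost $\cV=\cV(u)$. Sums over $k$ run from $0$ to $K-1$. The next lemma shows that the time scales below $\Theta_k$ are negligible.

\begin{lemma}\label{lem-tau}
We have $\sum_k\omega_k2^{-L}\tau_k\le\cV$.
\end{lemma}
\textbf{Proof:}
Let $M_k=\sum_{j\in P'_k}\mu_j$. Consider the deterministic one-machine schedule of cost $F$. By (\ref{integral}) with $a=(\mu_j)_j$, its unfinished weight exceeds $\omega_k$ at all times $t<M_k$. Integrating (\ref{geom}) in time and using Lemma \ref{lem-single}, we get $\sum_k\omega_kM_k\le2F\le2m\kappa\cV$.

Let $j_k$ be a job of $P'_k$ with the largest mean. By (\ref{geom}), the indices $k$ for which $j_k$ is $k$-heavy contribute at most $2\sum_jw_j\mu_j$ to $\sum_k\omega_k\mu_{j_k}$. If $j_k$ is $k$-light, the set $\Sel_k\big((w_j\mu_j)_j\big)\subset B_k$ has weight at least $2\omega_k$, and each of its jobs has mean at least $\mu_{j_k}/2$. Then $\omega_k\mu_{j_k}\le\sum_{i\in B_k}w_i\mu_i$. The blocks being disjoint, $\sum_k\omega_k\mu_{j_k}\le3\cV$. Altogether, $\sum_k\omega_k\tau_k\le(2\kappa+3)\cV\le2^L\cV$.
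\hfill$\Box$

\bigskip

For $0\le k<K$ and $\theta>0$, introduce
$$\Lambda_k(\theta)=\sum_{j\in P_k}h_j(\theta),\qquad W_k(\theta)=\sum_{j\in B_{k+1}}v_j(\theta).$$
We say that $\theta$ is \emph{$k$-feasible} if
\begin{equation}\label{feas}
\Lambda_k(\theta)\le m-\sqrt m\qquad\text{and}\qquad W_k(\theta)\le6\theta\big(m-\Lambda_k(\theta)\big).
\end{equation}
Roughly speaking, this means that the machines which are typically not blocked can process the short work of $B_{k+1}$ in a time of order $\theta$. By Markov's inequality, $\PP(X_j>\theta)\le\mu_j/\theta\le1/8$ for $j\in P_k$ and $\theta\ge8\tau_k$. Hence
\begin{equation}\label{large}
\Lambda_k(\theta)\le\frac{2m\tau_k}\theta\le\frac m4\le m-\sqrt m,\qquad\theta\ge8\tau_k.
\end{equation}
Since also $W_k(\theta)\le m\tau_k$, the largest element of $\Theta_k$ is $k$-feasible. The \emph{critical scale} $\theta^*_k$ is the smallest $k$-feasible element of $\Theta_k$. The \emph{blocking cost} is
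$$b_k=\sum_{i\ge-L}2^i\tau_k\,\psi\big(\Lambda_k(2^i\tau_k)\big).$$

\begin{proposition}\label{prop-block}
We have $\sum_k\omega_kb_k\le12\cV$.
\end{proposition}
\textbf{Proof:}
Let $\theta\in\Theta_k$. On the event $\{U(\theta)\le\omega_k\}$, apply (\ref{integral}) with $a=h(\theta)$, $P=P_k$ and $A=\{j:C_j>\theta\}$. The jobs outside $A$ are $\theta$-short and have been started by $\theta$, so $Z_\theta(\theta)\ge\Lambda_k(\theta)$ on this event. Lemma \ref{lem-bell}(a) then gives $\PP(U(\theta)>\omega_k)\ge\psi(\Lambda_k(\theta))$. As $U$ is non-increasing,
$$\theta\,\psi(\Lambda_k(\theta))\le2\int_{\theta/2}^\theta\PP(U(t)>\omega_k)\,dt.$$
Multiply by $\omega_k$ and sum over $\theta\in\Theta_k$ and over $k$. By (\ref{geom}) and (\ref{cost}), the terms with $i\le L$ contribute at most $4\cV$.

For $i>L$, use $\psi(y)\le\EE[\Pi_y(\Pi_y-1)]/(m(m-1))\le2y^2/m^2$ and (\ref{large}). The corresponding term of $b_k$ is at most $8\cdot2^{-i}\tau_k$. By Lemma \ref{lem-tau}, these terms contribute at most $8\cV$.
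\hfill$\Box$

\bigskip

The strategy $u$ may process the short work of a block much earlier than $u^*$ does, at a time when fewer machines are blocked. The following proof shows that this brings no substantial gain. The number of free machines is then larger, but the weight that is kept waiting is larger at least in the same proportion.

\begin{proposition}\label{prop-scale}
We have $\sum_k\omega_k\theta^*_k\lesssim\cV$.
\end{proposition}
\textbf{Proof:}
Let $t_k=\min\{t\ge0:\wb U(t)\le\omega_k/4\}$. By (\ref{geom}) and (\ref{cost}), $\sum_k\omega_kt_k\le8\cV$. The indices with $\theta_k^*=2^{-L}\tau_k$ are covered by Lemma \ref{lem-tau}. For any other index, $\theta=\theta^*_k/2$ belongs to $\Theta_k$ and is not $k$-feasible.

The indices with $\theta<2t_k$ contribute at most $32\cV$. If $\Lambda_k(\theta)>m-\sqrt m$, then
$$\psi(\Lambda_k(\theta))\ge c_0:=\inf_{l\ge2}\PP\big(\Pi_{l-\sqrt l}\ge l\big),$$
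and $c_0>0$ by the central limit theorem. In this case $\theta^*_k\le2b_k/c_0$, and Proposition \ref{prop-block} applies. It remains to treat the indices for which
\begin{equation}\label{hard}
\theta\ge2t_k,\qquad\varphi:=m-\Lambda_k(\theta)\ge1,\qquad W_k(\theta)>6\theta\varphi.
\end{equation}
Fix such an index. Write $y_j(t)=\PP(C_j>t)$, so that $\sum_jw_jy_j(t)=\wb U(t)$.

\medskip

\emph{Step 1.} We claim that
\begin{equation}\label{price}
\nu_\theta(t_k)\le2\varphi\qquad\text{and}\qquad\nu_\theta(t)\le\frac{8\varphi}{\omega_k}\,\wb U(t)\quad\text{for }t<t_k.
\end{equation}
Put $\Phi(y)=m-\sum_j(1-y_j)h_j(\theta)$. By Lemma \ref{lem-bell}(b), $0\le\nu_\theta(t)\le\Phi(y(t))$ for $t\le\theta$. If $h_j(\theta)=\infty$, then $y_j(t)=1$ for all these $t$. Hence $\Phi$ is finite and affine on the convex hull of the vectors $y(t)$, $t\le\theta$.

Let $y$ belong to this hull and satisfy $\sum_jw_jy_j\le\omega_k$. For a $k$-heavy job we have $w_j\PP(X_j>\theta)\le\wb U(\theta)\le\omega_k/4$, and so $h_j(\theta)\le1$. Moreover, the sum of the $y_j$ over the $k$-heavy jobs is at most $1$. Applying Lemma \ref{lem-sel} with $a=h(\theta)$ to the $k$-light jobs of $P_k$, we obtain
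$$\Lambda_k(\theta)\le\sum_{j\in\JJ}(1-y_j)h_j(\theta)+1,\qquad\text{that is,}\qquad\Phi(y)\le\varphi+1\le2\varphi.$$
The choice $y=y(t_k)$ gives the first part of (\ref{price}). For $t<t_k$, take $\alpha=\omega_k/(4\wb U(t))\in\,]0,1[$ and $y=\alpha y(t)+(1-\alpha)y(t_k)$. Then $\sum_jw_jy_j\le\omega_k/2$. Since $\Phi(y(t_k))\ge0$, we get $\alpha\Phi(y(t))\le\Phi(y)\le2\varphi$, which is the second part.

\medskip

\emph{Step 2.} Let $D_k=B_k\cup B_{k+1}$. We claim that
\begin{equation}\label{volume}
\EE\sum_{j\in D_k}X_jI_{\{C_j\le t_k\}}\ge\theta\varphi.
\end{equation}
Apply Lemma \ref{lem-sel} with $a=v(\theta)$ and $y=y(t_k)$ to the $k$-light jobs of $B_{k+1}$, and recall that $\Sel_k(v(\theta))\subset B_k$. For the $k$-heavy jobs of $B_{k+1}$ we have $y_j(t_k)\le1/4$. Since $1-y_j(t_k)\le\PP(S_j\le t_k)$, it follows from (\ref{indep}) that
$$W_k(\theta)\le2\sum_{j\in D_k}\PP(S_j\le t_k)\,v_j(\theta)=2\,\EE\sum_{j\in D_k}X_jI_{\{X_j\le\theta,\,S_j\le t_k\}}.$$
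By (\ref{hard}), the last expectation exceeds $3\theta\varphi$. The jobs still running at $t_k$ contribute at most $\theta\nu_\theta(t_k)\le2\theta\varphi$ to it. This proves (\ref{volume}).

\medskip

\emph{Step 3.} Let $\rho(t)$ be the expected number of jobs that are running at $t$ and satisfy $X_j\le2t$. Let $\rho_k(t)$ be the same quantity for the jobs of $D_k$ only. Each job belongs to at most two of the sets $D_k$, so $\sum_k\rho_k\le2\rho$. Every job satisfies $X_j\le2t$ throughout the second half of its run. Consequently (\ref{volume}) gives
$$\theta\varphi\le2\int_0^{t_k}\rho_k(t)\,dt.$$
For $t<t_k$ we have $2t\le\theta$, and so $\rho(t)\le\nu_\theta(t)\le8\varphi\wb U(t)/\omega_k$ by (\ref{price}). Therefore, with $0/0=0$,
$$\omega_k\theta^*_k=2\omega_k\theta\le32\int_0^\infty\wb U(t)\,\frac{\rho_k(t)}{\rho(t)}\,dt.$$
The sum of the right-hand sides over all the indices satisfying (\ref{hard}) is at most $64\cV$.
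\hfill$\Box$

\bigskip

We now turn to the list strategy. Let $T_k$ be the start time under $u^*$ of the last job of $P_k$, with $T_K=0$.

\begin{proposition}\label{prop-level}
For $0\le k<K$, we have $\EE[T_k-T_{k+1}]\lesssim\theta^*_k+b_k$.
\end{proposition}
\textbf{Proof:}
Let $\theta>0$, and suppose that at most $m-f$ jobs of $P_k$ are $\theta$-long, where $f\ge1$. During $[T_{k+1}+\theta,T_k[$, all the machines run jobs of $P_k$, and the $\theta$-short jobs of $P_{k+1}$ are already completed. So at least $f$ machines run $\theta$-short jobs of $B_{k+1}$, and
\begin{equation}\label{path}
T_k-T_{k+1}\le\theta+\frac1f\sum_{j\in B_{k+1}}X_jI_{\{X_j\le\theta\}}.
\end{equation}
We will apply (\ref{path}) at a suitable random scale.

\medskip

\emph{Step 1: Poisson representation.} For $i\ge0$, put $\theta_i=2^i\theta^*_k$, $\lambda_i=\Lambda_k(\theta_i)$ and $\psi_i=\psi(\lambda_i)$. Put also $\varphi=m-\lambda_0$. By (\ref{feas}), $\lambda_i\le\lambda_0\le m-\sqrt m$. Let $\eta_{j,i}$, for $j\in P_k$ and $i\ge0$, be independent Poisson variables with means $h_j(\theta_i)-h_j(\theta_{i+1})$. Almost surely, only finitely many of them are non-zero.

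The sizes can be generated as follows, independently for the different jobs. If $\eta_{j,i}=0$ for all $i$, draw $X_j$ from its conditional law given $X_j\le\theta_0$. Otherwise, draw it from its conditional law given $\theta_i<X_j\le\theta_{i+1}$, where $i$ is the largest index with $\eta_{j,i}\ge1$. This gives the correct distribution, since $\PP(\eta_{j,l}=0\text{ for all }l\ge i)=e^{-h_j(\theta_i)}=\PP(X_j\le\theta_i)$.

The variable $N_i=\sum_{j\in P_k}\sum_{l\ge i}\eta_{j,l}$ is Poisson with mean $\lambda_i$. At most $N_i$ jobs of $P_k$ are $\theta_i$-long, and
\begin{equation}\label{medium}
\sum_{j\in P_k}X_jI_{\{\theta_0<X_j\le\theta_i\}}\le\sum_{l<i}\theta_{l+1}(N_l-N_i).
\end{equation}

\medskip

\emph{Step 2: choice of the scale.} Put $f_i=m-N_i$. Call the index $i$ \emph{good} if
$$f_i>\frac{\varphi}{16(i+1)}\qquad\text{and}\qquad N_l-N_i\le17(i-l)^2f_i\quad\text{for all }0\le l<i,$$
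and \emph{bad} otherwise. Almost surely, all large indices are good. Let $\iota$ be the smallest good index, and let $Y=\sum_{j\in B_{k+1}}X_jI_{\{X_j\le\theta_0\}}$. Apply (\ref{path}) with $\theta=\theta_\iota$ and $f=f_\iota$. Using (\ref{medium}), $\sum_{d\ge1}d^22^{1-d}=12$ and $\iota+1\le\theta_\iota/\theta_0$, we find
$$T_k-T_{k+1}\le205\,\theta_\iota+\frac{16\,Y\theta_\iota}{\theta_0\varphi}.$$

Increasing one of the variables $\eta_{j,l}$ cannot turn a bad index into a good one, so $\theta_\iota$ is a non-decreasing function of them. Let $\theta^{(j)}\le\theta_\iota$ be the value obtained when all the variables $\eta_{j,l}$ of job $j$ are replaced by zero. It is independent of $X_j$, and it equals $\theta_\iota$ on $\{X_j\le\theta_0\}$. Hence, by (\ref{feas}),
$$\EE[Y\theta_\iota]=\sum_{j\in B_{k+1}}v_j(\theta_0)\,\EE\theta^{(j)}\le W_k(\theta_0)\,\EE\theta_\iota\le6\theta_0\varphi\,\EE\theta_\iota.$$
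Since $\theta_\iota=\theta_0+\sum_{i<\iota}\theta_i$, we have shown that
\begin{equation}\label{dur}
\EE[T_k-T_{k+1}]\le301\,\EE\theta_\iota\le301\Big(\theta_0+\sum_{i\ge0}\theta_i\,\PP(i\text{ is bad})\Big).
\end{equation}

\medskip

\emph{Step 3: probability of a bad index.} By Lemma \ref{lem-poisson}(b) with $y=\lambda_i$, $z=\lambda_0$ and $d=i+1$, the first condition fails with probability at most $6\psi_i+e^{-i-1}$. The second condition is void for $i=0$. For $i\ge1$, put
$$s_l=\frac m{m-\lambda_l},\qquad r=\max_{0\le l<i}\frac{s_l}{16(i-l)}.$$
Lemma \ref{lem-poisson}(c), applied with $y=\lambda_i$, $z=\lambda_l$ and $d=i-l$ for a maximizing $l$, gives
$$\PP(f_i\le r)\le6\psi_i+6\sum_{l<i}e^{-(i-l)}\psi_l.$$
Suppose that $f_i>r$ and that the second condition fails for some $l=i-d$. Then
$$N_l-m=N_l-N_i-f_i>16d^2f_i>d\,s_l.$$
By Lemma \ref{lem-poisson}(a), the event $\{N_l-m>d\,s_l\}$ has probability at most $e^{-d}\psi_l$. Altogether,
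$$\PP(i\text{ is bad})\le12\psi_i+e^{-i-1}+7\sum_{l<i}e^{-(i-l)}\psi_l.$$
Substitute this in (\ref{dur}). Since $\theta_i=2^{i-l}\theta_l$ and $2<e$, we obtain $\EE[T_k-T_{k+1}]\lesssim\theta_0+\sum_{i\ge0}\theta_i\psi_i\le\theta^*_k+b_k$.
\hfill$\Box$

\bigskip

We can now state the main theorem.

\begin{theorem}\label{th-main}
There is an absolute constant $C$ such that, for any $m\ge2$, any positive weights and any independent sizes with finite means, the list strategy $u^*$ satisfies
$$\cV(u^*)\le C\,\log\Big(2+\min\Big\{\frac nm,\Delta\Big\}\Big)\,\inf_{u\in\cU}\cV(u).$$
If the distributions have finite support and the data are rational, the list can be computed deterministically in time polynomial in the size of the input.
\end{theorem}
\textbf{Proof:}
Under $u^*$, a job of $B_l$ starts no later than $T_{l-1}=\sum_{k=l-1}^{K-1}(T_k-T_{k+1})$. By (\ref{weight}), $\sum_{l\le k+1}w(B_l)\le48(L+1)\omega_k$. Therefore
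$$\cV(u^*)\le\sum_{j\in\JJ}w_j\mu_j+48(L+1)\sum_k\omega_k\,\EE[T_k-T_{k+1}].$$
By Proposition \ref{prop-level}, the last sum is $\lesssim\sum_k\omega_k(\theta^*_k+b_k)$. By Propositions \ref{prop-block} and \ref{prop-scale}, this is $\lesssim\cV(u)$ for every $u\in\cU$ of finite cost. The inequality follows from (\ref{cost}) and $L+1\lesssim\log\kappa$.

There are at most $3+\log_2(w(\JJ)/\min_jw_j)$ stages, and each of them sorts the jobs at most $4L+4$ times. All the quantities involved are rational numbers of polynomial length, except the hazards. These are logarithms of such numbers and are needed only up to a factor $2$.
\hfill$\Box$

\bigskip

\begin{corollary}\label{cor-main}
The following assertions hold.
\begin{itemize}
\item[(a)] The expected total weighted completion time on identical machines admits a polynomial-time $O(\log n)$-approximation and a polynomial-time $O(\log(2+\Delta))$-approximation, with respect to an optimal non-anticipative strategy.
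\item[(b)] The strategies that intervene only at time $0$ and immediately after completions are sufficient up to a factor $O(\log\kappa)$. Disclosing the size of each job at its start reduces the optimal cost by at most the same factor.
\end{itemize}
\end{corollary}
\textbf{Proof:}
The strategy $u^*$ is non-anticipative and intervenes only at these moments, while $\cU$ contains all the strategies under comparison. For $m=1$, use \cite{rothkopf66}.
\hfill$\Box$

\begin{remark}
The logarithm enters only through (\ref{weight}), that is, through the need to postpone a separate set of jobs for each time scale. No attempt was made to optimize the constant $C$. Since the list depends on the whole instance, $u^*$ is not an index rule, and there is no conflict with the lower bound of \cite{eberle19}.
\end{remark}

\section{Example}
\label{sec-example}
We show that the logarithmic loss is inherent in the use of a fixed order. In the instance below, each time scale has its own class of risky jobs. An adaptive controller finds out during the first series of impulses which class has become dangerous, and postpones this class. A list has to decide in advance.

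Take $m=2$, unit weights, an integer $D\ge2$ and $N=2^{D+1}$. There are $D$ classes of $N$ jobs each, so that $n=DN$. For $i=1,\ldots,D$, put
$$s_i=D^24^i,\qquad q_i=\frac{2^{-i}}D.$$
A job of class $i$ has size $s_i$ with probability $q_i/N$, and size $0$ otherwise. As usual for Bernoulli jobs, a job of size $0$ is seen to complete at once. We have $\Delta=D2^{2D+1}-1$ and
\begin{equation}\label{ex}
q_iq_l\min\{s_i,s_l\}=2^{-|i-l|},\qquad\sum_iq_i\le\frac1D,\qquad\sum_j\mu_j=\sum_iq_is_i\le DN.
\end{equation}

\begin{lemma}\label{ex-list}
If $u\in\cU$ starts the jobs in an order which is deterministic, or depends only on $\xi$, then $\cV(u)\ge3D^2N/256$.
\end{lemma}
\textbf{Proof:}
By conditioning on $\xi$, we may assume that the order is deterministic. Let $n_i$ be the number of jobs of class $i$ in its first half, so that $\sum_in_i=DN/2$. Let $X'$ be the second largest size in the first half. No job of the second half can start before time $X'$. Since $(1-q_i/N)^N\ge1/2$,
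$$\PP(X'\ge s_i)\ge\frac12\binom{n_i}2\frac{q_i^2}{N^2}.$$
With $s_0=0$, we have $s_i-s_{i-1}\ge3s_i/4$. By (\ref{ex}) and convexity,
$$\EE X'\ge\sum_i(s_i-s_{i-1})\PP(X'\ge s_i)\ge\frac3{8N^2}\sum_i\binom{n_i}2\ge\frac{3D}{8N^2}\binom{N/2}2\ge\frac{3D}{128}.$$
The second half contains $DN/2$ jobs, and the result follows.
\hfill$\Box$

\begin{lemma}\label{ex-adapt}
There is a non-anticipative strategy $u$ with $\cV(u)\le15DN$.
\end{lemma}
\textbf{Proof:}
At time $0$, start the jobs one after the other until a job $a$ of non-zero size appears. If there is none, the cost is zero. If $a$ has class $i$, list the remaining jobs by non-increasing distance $|l-i|$ of their class $l$ to $i$, and follow this list.

While a job is waiting, two earlier jobs are running, and two jobs $b,b'$ run together for a time at most $\min\{X_b,X_{b'}\}$. Hence $\sum_jS_j$ is at most the sum, over the pairs $\{b,b'\}$, of $\min\{X_b,X_{b'}\}$ multiplied by the number of jobs started after both. Given $a$, the remaining sizes are independent and keep their original distributions.

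Job $a$ has class $i$ with probability at most $q_i$, and then a remaining job of class $l$ is followed by at most $(2|i-l|+1)N$ jobs. By (\ref{ex}), the pairs containing $a$ contribute in expectation at most
$$\sum_{i,l}2^{-|i-l|}\,(2|i-l|+1)N\le11DN.$$
Job $a$ exists with probability at most $1/D$, so the other pairs contribute at most
$$\frac1D\cdot DN\sum_{i,l}2^{-|i-l|}\le3DN.$$
Adding $\sum_j\mu_j\le DN$ gives the result.
\hfill$\Box$

\bigskip

Define the \emph{adaptivity gap} of an instance as the ratio of the cost of its best list strategy to the optimal non-anticipative cost.

\begin{corollary}
The supremum of the adaptivity gap over the instances with at most $n$ jobs is $\Theta(\log n)$ as $n\to\infty$. Its supremum over the instances with squared coefficients of variation at most $\Delta$ is $\Theta(\log\Delta)$ as $\Delta\to\infty$.
\end{corollary}
\textbf{Proof:}
The upper bounds are given by Theorem \ref{th-main}. By Lemmas \ref{ex-list} and \ref{ex-adapt}, the instance above has a gap of at least $D/1280$. It has $D2^{D+1}$ jobs and squared coefficients of variation below $D2^{2D+1}$, and it suffices to take the largest $D$ compatible with the given bound.
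\hfill$\Box$

\bigskip

Note that the lower bound uses only two machines, unit weights and Bernoulli jobs, and that it also covers random orders and deliberate idleness. Any improvement on the order of the guarantee in Theorem \ref{th-main}, as a function of $n$ or of $\Delta$, must therefore let the order of the jobs depend on the observed sizes.

\end{document}
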